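\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\pd}{\partial}
\newcommand{\re}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\ov}{\overline}
\newcommand{\ti}{\tilde}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Recovering a quasilinear conductivity on the reachable set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify exactly what the Dirichlet-to-Neumann map of $\nabla\cdot(a(x,u,\nabla u)\nabla u)=0$ determines, in every dimension $n\ge2$. Two smooth conductivities have the same map if and only if they agree at every point $(x,u(x),\nabla u(x))$ attained by a solution. No analyticity, smallness, decay, or knowledge of the $x$-dependence is assumed. For conductivities $a(u,\nabla u)\ge1$ every point is attained, which gives global uniqueness. For $x$-dependent conductivities, an example shows that global uniqueness is false.
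\end{abstract}

\section{Introduction}

\subsection{Statement of results}
Fix a smooth bounded domain $\Omega\subset\re^n$, $n\ge2$, and put $\mc J=\ov\Omega\times\re\times\re^n$. We study the problem
\begin{equation}\label{eq}
\nabla\cdot(a(x,u,\nabla u)\nabla u)=0\ \text{ in }\Omega,\qquad u|_{\pd\Omega}=f.
\end{equation}
A real function $a(x,s,p)\in C^\infty(\mc J)$ is called \textit{admissible} if it has two properties.

\medskip\noindent
\textit{Ellipticity:} the matrix $S:=aI+\frac12(p\otimes a_p+a_p\otimes p)$ is positive definite on $\mc J$. Testing with a vector orthogonal to $p$ then gives $a>0$.

\medskip\noindent
\textit{Solvability:} for each $f\in C^\infty(\pd\Omega)$, problem \eqref{eq} has a solution $u_f\in C^\infty(\ov\Omega)$.

\medskip
Both properties follow from the natural growth conditions
\begin{equation}\label{grow}
S\ge\lambda_0(|s|)I,\qquad a+|p||a_p|+|a_s|+|a_x|\le\mu_0(|s|),
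\end{equation}
with $\lambda_0>0$ non-increasing and $\mu_0$ non-decreasing; see \cite[Ch.~4]{LaU} and \cite[Ch.~15]{GT}. In particular the conductivities $a(s,p)$ of \cite{Sh} are admissible.

The solution $u_f$ is unique by Lemma \ref{lem:direct}. Write $ju(x)=(x,u(x),\nabla u(x))$. The Dirichlet-to-Neumann (DN) map and the \textit{reachable set} are
$$
\Gamma_a(f)=a(ju_f)\frac{\pd u_f}{\pd\nu}\Big|_{\pd\Omega},\qquad
\mc R_a=\{ju_f(x):x\in\ov\Omega,\ f\in C^\infty(\pd\Omega)\}.
$$

\begin{thm}\label{thm:main}
Let $a$ and $\ti a$ be admissible. Then $\Gamma_a=\Gamma_{\ti a}$ if and only if $a=\ti a$ on $\mc R_a$. The set $\mc R_a$ is open in $\mc J$ and contains $\{p=0\}$.
\end{thm}

Thus every admissible $a(x,s,p)$ is determined on an open neighborhood of $\{p=0\}$, and two conductivities that are analytic in $p$ and have the same DN map coincide. In the homogeneous case, analyticity is not needed.

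\begin{thm}\label{thm:hom}
If $a=a(s,p)\ge1$ is admissible, then $\mc R_a=\mc J$. Hence $\Gamma_a=\Gamma_{\ti a}$ implies $a\equiv\ti a$ for every admissible $\ti a$.
\end{thm}

In general, $\mc R_a$ cannot be replaced by $\mc J$ in Theorem \ref{thm:main}.

\begin{thm}\label{thm:ex}
On every $\Omega$ there are conductivities $a\not\equiv\ti a$ with $\Gamma_a=\Gamma_{\ti a}$. Both satisfy \eqref{grow} with $\lambda_0=1$, and both equal $1$ for small $|p|$.
\end{thm}

\subsection{Discussion}
For linear conductivities $a(x)$, uniqueness is due to Sylvester and Uhlmann \cite{SU} for $n\ge3$ and to Nachman \cite{N} for $n=2$. Sun \cite{S} treated $a(x,u)$. Mu\~noz and Uhlmann \cite{MU} recovered $a(u,\nabla u)$ under assumptions on its holomorphic extension.

Our starting point is the work of Shankar \cite{Sh}. There a smooth $a(s,p)$ is recovered for small gradients, and for all gradients if it is analytic, or if it is uniformly elliptic with $|a_s|\le\varepsilon_0/|p|$ for a small $\varepsilon_0$. The general case $a(x,s,p)$ is left open in that paper.

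Later results on $a(x,u,\nabla u)$ use higher order linearization at constant solutions. See \cite{CFKKU} for $n\ge3$, \cite{LW} for $n=2$, and \cite{KKU,WZ} for partial data. This method needs only small boundary data, but it sees only the Taylor series at $p=0$, so recovering $a$ requires analyticity in $p$. For restricted measurements see \cite{K}, and for the weighted $p$-Laplacian see \cite{LL,pL}. Reachable sets are familiar from semilinear problems \cite{IS,JNS}. To our knowledge, a general smooth $a(x,s,p)$ had not been recovered on any open subset of $\mc J$.

The obstacle is that the linearization at a nonconstant solution is anisotropic and has a drift. In the plane such operators are covered by \cite{IUY}. For $n\ge3$, rigidity of the Euclidean and conformally Euclidean metrics was proved in \cite{L,MS}, and the preprint \cite{O} announces uniqueness for all smooth metrics. These results concern self-adjoint operators and do not apply here.

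\medskip
For $n\ge3$, our proof has three ingredients.

\medskip
1. A local uniqueness theorem for linear operators with drift, Proposition \ref{prop:lin}.

\medskip
2. A continuity argument. The first solution whose jets meet $\supp(a-\ti a)$ does so at a single point, so local linear uniqueness is enough.

\medskip
3. Differentiation of the gauge with respect to the boundary data, Lemma \ref{lem:gauge}. This shows that the gauge is trivial.

\medskip
The scheme of Section \ref{sec:local} follows \cite{O}: represent the transfer of solutions by a kernel at a small scale, cancel the affine part, and interpolate to get a superlinear bound. No theorem of \cite{O} is used. Our estimate for the kernel is modelled on the $L^2$ methods of H\"ormander \cite{H} and Berndtsson \cite{B}. Embedding by solutions comes from \cite{LLS}, and differentiating the gauge goes back to \cite{SuU}. Boundary determination at a nonconstant solution is the method of \cite{Sh}.

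Sections \ref{sec:lin}--\ref{sec:bdy} treat the linearization, prescribed jets, and boundary determination. Sections \ref{sec:est} and \ref{sec:local} contain the linear theory, and Section \ref{sec:gauge} studies the gauge. The theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}

Objects associated with $\ti a$ carry a tilde. Operators have real coefficients, and closeness of boundary data or coefficients refers to the $C^\infty$ topology. We freely use unique continuation for second order elliptic equations with smooth coefficients, from open sets and from Cauchy data.

\subsection{The linearized problem}\label{sec:lin}

Put $A=ap$, so that $S$ is the symmetric part of $A_p$. The linearized operator is
$$
L_fv=\nabla\cdot\big(A_p(ju_f)\nabla v+A_s(ju_f)v\big).
$$

\begin{lem}\label{lem:direct}
The solution $u_f$ is unique, lies between $\min f$ and $\max f$, and depends smoothly on $f$. Its derivative in the direction $h$ is the unique solution $v_h$ of $L_fv_h=0$, $v_h|_{\pd\Omega}=h$. If $h>0$, then $v_h>0$.
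\end{lem}

\begin{proof}
Consider any $L=\nabla\cdot(J\nabla+\beta)$ where $J$ has positive definite symmetric part. The transpose $L^t$ has no zeroth order term, so it obeys the maximum principle. By the Fredholm alternative, the Dirichlet problems for $L$ and $L^t$ are uniquely solvable.

Let $Lv=0$ with $v>0$ on $\pd\Omega$. For smooth $\theta\ge0$, solve $L^tw=-\theta$ with $w|_{\pd\Omega}=0$. Then $w\ge0$, and
$$
\int_\Omega\theta v=-\int_{\pd\Omega}v\,(J\nu\cdot\nu)\,\pd_\nu w\ge0 .
$$
So $v\ge0$, and $v>0$ by the strong maximum principle.

The difference of two solutions of \eqref{eq} satisfies an equation of this form, which gives uniqueness. Smooth dependence follows from the implicit function theorem in each $C^{k,\alpha}$. The bounds on $u_f$ are the maximum principle for $\nabla\cdot a(ju_f)\nabla$.
\end{proof}

Given $f$, $x\in\ov\Omega$ and $s_0\in\re$, Lemma \ref{lem:direct} provides a unique smooth function $\sigma(t)$, $0\le t\le1$, such that
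\begin{equation}\label{path}
f_t=s_0+t(f-s_0)+\sigma(t)\quad\text{satisfies}\quad u_{f_t}(x)=u_f(x).
\end{equation}
This path joins the constant $u_f(x)$ to $f$, and $|\sigma|\le2\sup|f-s_0|$.

\subsection{Solutions with prescribed jets}\label{sec:jet}

We recall the Runge theorem of Lax and Malgrange \cite{Lax,Mal}, together with a standard consequence; see also \cite[Appendix A]{LLS}.

\begin{lem}\label{lem:jet}
Let $P$ be a smooth second order elliptic operator on a convex open set $D$. A solution of $Pv=0$ near a finite union of disjoint closed balls in $D$ is, on these balls, a $C^\infty$ limit of solutions in $D$. At finitely many distinct points, the $2$-jets of a solution in $D$ can be prescribed subject only to the equation at those points.
\end{lem}

The operator $L_f$ extends to a ball containing $\ov\Omega$, so the last statement applies to the solutions $v_h$ at points of $\ov\Omega$. In particular, $f\mapsto(u_f(x),\nabla u_f(x))$ is a submersion, and $\mc R_a$ is open in $\mc J$. It contains $\{p=0\}$ because constants solve \eqref{eq}.

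\subsection{Boundary determination}\label{sec:bdy}

\begin{prop}\label{prop:bdy}
Let $\Gamma_a=\Gamma_{\ti a}$. For all $f$ and $h$, the following hold on $\pd\Omega$:
$$
\nabla\ti u_f=\nabla u_f,\quad \nabla\ti v_h=\nabla v_h,\quad \ti a(ju_f)=a(ju_f),\quad \ti S(ju_f)=S(ju_f).
$$
\end{prop}

\begin{proof}
Fix $x_0\in\pd\Omega$ and $s\in\re$, and let $e_n$ be the inner normal at $x_0$. For $f$ with $f(x_0)=s$, record the tangential gradient $p'$ and the normal flux $m=A_n$ of $u_f$ at $x_0$. The pairs $(p',m)$ fill a connected open set $O\ni0$, which is the same for $a$ and $\ti a$. Since $\pd_{p_n}A_n>0$, the normal derivative is a smooth function $p_n=N(p',m)$ on $O$.

Let $\xi$ be a unit tangent vector and put $J=A_p$. Write $J_{\xi n}=\xi\cdot Je_n$, and similarly for the other entries. Freezing coefficients, the linearized DN map has principal symbol $-iT$ at $(x_0,\xi)$, where $T=J_{n\xi}+\lambda J_{nn}$ and $\lambda$ is the root in the upper half plane of
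$$
J_{nn}\lambda^2+(J_{\xi n}+J_{n\xi})\lambda+J_{\xi\xi}=0 .
$$
Hence $T=\ti T$ on $O$, and
$$
2\,\mathrm{Re}\,T=J_{n\xi}-J_{\xi n},\qquad |T|^2=J_{\xi\xi}J_{nn}-J_{\xi n}J_{n\xi}.
$$
On a vertical plane $\{(p_0'+t\xi,m)\}$, put $F=\xi\cdot A$. From $dm=J_{n\xi}dt+J_{nn}dN$ and $dF=J_{\xi\xi}dt+J_{\xi n}dN$ we get
\begin{equation}\label{CR}
F_t=|T|^2N_m,\qquad F_m=-N_t-2(\mathrm{Re}\,T)N_m.
\end{equation}
Eliminating $F$, we see that $N$ and $\ti N$ solve the same linear equation in $(t,m)$. It is elliptic because $T\notin\re$.

On the line $p'=t\xi$, $m=0$, we have $N=0$, $N_m=1/a$ and $F=ta$. So \eqref{CR} gives $\pd_t(t^2a^2)=2t|T|^2$, which determines $a$ there for small $t$. Thus $N$ and $\ti N$ have the same Cauchy data on this line, and they agree on a ball around $0$.

If $N=\ti N$ on an open subset of a ball in $O$, then unique continuation in the vertical planes through that subset gives $N=\ti N$ on the whole ball. Hence $N=\ti N$ on $O$, that is, $\nabla\ti u_f(x_0)=\nabla u_f(x_0)$. Since $m=aN=\ti aN$, we have $a=\ti a$ on the open set of gradients attained at $(x_0,s)$, and so $S=\ti S$ there. Differentiating in $f$ gives the claim for $v_h$.
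\end{proof}

\subsection{A weighted estimate}\label{sec:est}

In this subsection and the next, $n\ge3$ and $B=B_1\subset\re^n$. For small $c>0$, put $\Theta(x)=(1-c|x|^2)x$. Let $g$ be a smooth metric on $\ov B$ with $\|g-\Theta^*\delta\|_{C^3}\le c^2$, where $\delta$ is the Euclidean metric. Then $\|g-\delta\|_{C^3}\le Cc$.

Let $G_x(\xi,\xi)$ be the vector formed from the Christoffel symbols of $g$ at $x$. Then $G_x(\xi,\xi)=-c(2|\xi|^2x+4(x\cdot\xi)\xi)$, up to coefficients that are $O(c^2)$ in $C^1$. Writing $z=x-y$, we obtain for small $c$
\begin{equation}\label{mono}
-z\cdot\big(G_x(\xi,\xi)-G_y(\xi,\xi)\big)\ge c|z|^2|\xi|^2,\qquad x,y\in B.
\end{equation}

Put $\phi=\tau|z|^2$ and $W=e^\phi$. Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(B\times B,W\,dV_g\,dV_g)$. For $\alpha\in\{x,y\}$, let $\pd_\alpha$, $\nabla_\alpha$, $\Delta_\alpha$ be the coordinate gradient, the $g$-gradient and the $g$-Laplacian in the variable $\alpha$. The adjoint of $\Delta_\alpha$ is
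$$
\Delta_\alpha^*=W^{-1}\Delta_\alpha W=\Delta_\alpha+2\nabla_\alpha\phi\cdot\nabla_\alpha+U_\alpha,\qquad U_\alpha=|\nabla_\alpha\phi|^2+\Delta_\alpha\phi.
$$
Call $(k,\ell)$ a \textit{test pair} if $k\in H^2(B_y;L^2(B_x))$, $\ell\in L^2(B_y;H^2_0(B_x))$, both vanish for $|y|>1/3$, and $\Delta_x^*k=0$.

\begin{prop}\label{prop:est}
There is $c=c(n)>0$ such that for each $C_0$ and all $\tau\ge\tau_0(n,C_0)$ the following holds. Let $P,P'$ be operators of the form $\Delta_g+b\cdot\pd+q$ with $|b|\le c$ and $|q|\le C_0$. Let $M$ be a second order operator with measurable coefficients bounded by $\tau^{-2}$. Then every test pair satisfies
\begin{equation}\label{est}
\tau\|k\|^2\le C(n)\,\|(P+M)_yk-P'_x\ell\|^2.
\end{equation}
Moreover, for each $|y|<1/3$ and $\chi\in H^2_0(B)$,
\begin{equation}\label{fiber}
\int_BW|(P-\Delta_g)\chi|^2\,dV_g(x)\le\frac14\int_BW|\Delta_g\chi|^2\,dV_g(x).
\end{equation}
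\end{prop}

\begin{proof}
We mollify $Wk$ in $y$ and approximate $\ell$. So we may assume that $k$ is smooth in $y$, that $\ell\in C_c^\infty(B\times B)$, and that both vanish for $|y|>1/2$. By ellipticity, $k$ is smooth in the interior. Constants $C$ depend only on $n$, and $\tau$ is large depending on $c$ and $C_0$. Put
$$
\mb k=(k,\ell),\quad \mb D=(\pd_yk,\pd_x\ell),\quad d=\ell-k,\quad Y=\pd_yk+\pd_x\ell,
$$
$$
\mc N=\|\Delta_y^*k\|^2+\|\Delta_x^*\ell\|^2+\tau\|Y\|^2+\tau^2\|d\|^2+c\tau\||z|\mb D\|^2,
$$
$$
E_0=\tau\|\mb k\|^2,\qquad E_1=\|\mb D\|^2+\tau^2\||z|\mb k\|^2.
$$

\textbf{Step 1.} We bound $E_0$ and $E_1$ by $\mc N$.

Integrating the Euclidean divergences $\mathrm{div}_y(|z|^2zWk^2)$ and $\mathrm{div}_x(|z|^2zW\ell^2)$ gives
\begin{equation}\label{hardy}
\tau\||z|^2\mb k\|\le C\||z|\mb D\|.
\end{equation}
Hence $\tau^2\||z|\mb k\|^2\le\tau^2\|\mb k\|\,\||z|^2\mb k\|\le C(E_0\mc N/c)^{1/2}$. We also have $\|\nabla_yk\|^2=-\langle\Delta_y^*k,k\rangle+\frac12\langle U_yk,k\rangle$, and likewise for $\ell$ in the variable $x$. Therefore
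$$
E_1\le C\big(\mc N+E_0+(E_0\mc N/c)^{1/2}\big).
$$
Next, integrating $\mathrm{div}_y(yWk^2)+\mathrm{div}_x(yW\ell^2)$ gives
$$
\iint W\big(nk^2+2k\,y\cdot Y+2d\,y\cdot\pd_x\ell+2\tau(z\cdot y)(k+\ell)d\big)\,dx\,dy=0.
$$
So $E_0\le C(\mc N+(\mc NE_1)^{1/2})$. The two inequalities together yield
\begin{equation}\label{E}
E_0\le Cc^{-1/3}\mc N,\qquad E_1\le Cc^{-2/3}\mc N.
\end{equation}

\textbf{Step 2.} A commutator identity.

Let $\phi_{\alpha\beta}$ be the blocks of the covariant Hessian $\nabla^2\phi$ on the product. Then
\begin{align*}
[\Delta_\beta,\Delta_\alpha^*]w={}&4\phi_{\alpha\beta}:\nabla_\alpha\nabla_\beta w+2\nabla_\alpha\Delta_\beta\phi\cdot\nabla_\alpha w+2\nabla_\beta U_\alpha\cdot\nabla_\beta w\\
&+w\Delta_\beta U_\alpha+4\delta_{\alpha\beta}\Ric(\nabla_\alpha\phi,\nabla_\alpha w).
\end{align*}
Let $v$ have compact support in the variable $\alpha$. We pair with $v$ and integrate the first term by parts in $\alpha$. This shows that $-\langle[\Delta_\beta,\Delta_\alpha^*]w,v\rangle$ is the weighted integral of
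$$
4\phi_{\alpha\beta}(\nabla_\alpha v,\nabla_\beta w)+2v\nabla_\beta\Delta_\alpha\phi\cdot\nabla_\beta w-2v\nabla_\alpha\Delta_\beta\phi\cdot\nabla_\alpha w-vw\Delta_\beta U_\alpha .
$$
Now integrate the third term by parts in $\alpha$, and expand $\Delta_\beta U_\alpha$ by Bochner's formula. The integrand becomes
\begin{align*}
I_{\alpha\beta}(v,w)={}&4\phi_{\alpha\beta}(\nabla_\alpha v,\nabla_\beta w)+2v\nabla_\beta\Delta_\alpha\phi\cdot\nabla_\beta w+2w\nabla_\alpha\Delta_\beta\phi\cdot\nabla_\alpha v\\
&+\big(\Delta_\alpha\Delta_\beta\phi-2|\phi_{\alpha\beta}|^2-2\delta_{\alpha\beta}\Ric(\nabla_\alpha\phi,\nabla_\alpha\phi)\big)vw .
\end{align*}
Since $\Delta_x^*k=0$, we have $\langle\Delta_yk,\Delta_x\ell\rangle=-\langle[\Delta_y,\Delta_x^*]k,\ell\rangle$. Hence
\begin{equation}\label{id}
\|\Delta_yk-\Delta_x\ell\|^2=\|\Delta_y^*k\|^2+\|\Delta_x^*\ell\|^2+\iint W\mc I\,dV_g\,dV_g,
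\end{equation}
where $\mc I=I_{yy}(k,k)+I_{xx}(\ell,\ell)-2I_{xy}(\ell,k)$.

\medskip
\textbf{Step 3.} We estimate the terms of $\mc I$.

The Hessian terms add up to $4\nabla^2\phi(\Xi,\Xi)$, where $\Xi=(\xi,\xi')=(\nabla_x\ell,-\nabla_yk)$. This equals
$$
8\tau|\xi-\xi'|^2-8\tau z\cdot\big(G_x(\xi,\xi)-G_y(\xi,\xi)\big)-8\tau z\cdot G_y(\xi-\xi',\xi+\xi').
$$
Here $G_y=O(c)$ and $\xi-\xi'=g^{-1}(y)Y+O(c|z||\mb D|)$. By \eqref{mono} and Young's inequality,
$$
4\nabla^2\phi(\Xi,\Xi)\ge(8-C\sqrt c)\tau|Y|^2+c\tau|z|^2|\mb D|^2 .
$$

For the first order terms, note that $\Delta_\alpha\phi-2n\tau$ is $O(c\tau)$ in $C^2$, and that $\omega=\Delta_y\phi-\Delta_x\phi$ vanishes on the diagonal. So $\pd_x\omega+\pd_y\omega=O(c\tau|z|)$. Up to $O(c\tau|d||\mb D|)$, these terms add up to
$$
4k(\nabla_y\omega\cdot\nabla_yk-\nabla_x\omega\cdot\nabla_x\ell)=O(c\tau|k||Y|)+O(c\tau|z||k||\mb D|).
$$

The terms containing $\Delta_\alpha\Delta_\beta\phi$ or $\Ric$ are $O(c\tau+c\tau^2|z|^2)|\mb k|^2$.

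Finally, $|\phi_{xy}|^2$ is symmetric in $(x,y)$ and equals $(4n+O(c))\tau^2$. The function $\psi=|\phi_{xx}|^2-|\phi_{xy}|^2$ is $O(c\tau^2)$ in $C^2$ and vanishes on the diagonal. Thus $\psi=O(c\tau^2|z|)$, and by symmetry $\psi(x,y)+\psi(y,x)=O(c\tau^2|z|^2)$. The remaining terms of $\mc I$ are
\begin{multline*}
-2\big(|\phi_{xy}|^2d^2+\psi(y,x)k^2+\psi(x,y)\ell^2\big)\\
\ge-(8n+Cc)\tau^2d^2-Cc\tau^2\big(|z||d||\mb k|+|z|^2|\mb k|^2\big).
\end{multline*}

By Cauchy--Schwarz and \eqref{E}, the weighted integral of all the error terms is at most
$$
Cc\big((E_0\mc N/c)^{1/2}+(E_1\mc N)^{1/2}+E_0+E_1\big)\le Cc^{1/3}\mc N .
$$
We conclude that
\begin{equation}\label{Ibound}
\iint W\mc I\ge(8-C\sqrt c)\tau\|Y\|^2-(8n+Cc)\tau^2\|d\|^2+c\tau\||z|\mb D\|^2-Cc^{1/3}\mc N .
\end{equation}

\textbf{Step 4.} We absorb the negative term in $d$.

Let $\zeta(z)$ be a cutoff with $0\le\zeta\le1$, supported in $B_{1/4}$ and equal to $1$ near $0$. In the variables $(z,y)$,
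$$
\zeta Y+d\,\pd\zeta=\pd_z(\zeta d)+\pd_y(\zeta k).
$$
Take the Fourier transform in $y$, and keep the $n-1$ components orthogonal to the frequency. The last term drops out. To each remaining component we apply
$$
\int e^{\tau t^2}|w'|^2dt\ge2\tau\int e^{\tau t^2}|w|^2dt,\qquad w\in C_c^\infty(\re),
$$
which follows by expanding $\int e^{\tau t^2}|w'+2\tau tw|^2dt\ge0$. We get
$$
2(n-1)\tau\|\zeta d\|^2\le(1+Cc)\|\zeta Y+d\,\pd\zeta\|^2.
$$
Since $1-\zeta^2\le C|z|^4$, inequality \eqref{hardy} gives, for large $\tau$,
$$
2(n-1)\tau^2\|d\|^2\le(1+Cc)\tau\|Y\|^2+C\||z|\mb D\|^2 .
$$
Now $8n/(2(n-1))\le6<8$ because $n\ge3$. So \eqref{id} and \eqref{Ibound} imply, for small $c$,
\begin{equation}\label{N}
\mc N\le C\|\Delta_yk-\Delta_x\ell\|^2 .
\end{equation}

\textbf{Step 5.} The remaining terms.

By \eqref{E}, the lower order terms of $P$ and $P'$ have squared norm at most
$$
C(c^2E_1+C_0^2E_0/\tau)\le Cc^{4/3}\mc N.
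$$
The $H^2$ estimate in $y$, applied to $W^{1/2}k$, gives
$$
\|\pd_y^2k\|\le C\big(\|\Delta_y^*k\|+\tau\|\mb D\|+\tau^2\|k\|\big)\le Cc^{-1/3}\tau^{3/2}\mc N^{1/2}.
$$
So $\|M_yk\|^2\le Cc^{-2/3}\tau^{-1}\mc N$. All of these terms are absorbed in \eqref{N}. We fix $c$, and \eqref{est} follows from \eqref{E}.

For $k=0$, inequality \eqref{N} gives $\tau\|\pd_x\ell\|^2+\tau^2\|\ell\|^2\le C\|\Delta_x\ell\|^2$. No $y$-derivative occurs here, so this holds for each fixed $y$. It implies \eqref{fiber}.
\end{proof}

\subsection{Local uniqueness for linear operators}\label{sec:local}

We first show that a correspondence between solutions is a first order operator, up to a superlinear error.

\begin{lem}\label{lem:first}
There is $\varepsilon_0(n)>0$ with the following property. Let $P$ be smooth and elliptic on a convex open set $D\supset\ov B$. Suppose that on $B$ the second and first order coefficients of $P-\Delta$ are at most $\varepsilon_0$ in $C^3$, and the zeroth order coefficient is at most $C_0$ in $C^1$. Let $M$ be a second order operator whose coefficients are bounded by $\mu$ and supported in $\ov B_{1/4}$. Suppose that for each solution of $Pu=0$ in $D$ there is $V_u\in H^2(D)$, supported in $\ov B_{1/4}$, with
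$$
(P+M)(u+V_u)=0.
$$
If $\mu>0$ is small depending on $n$ and $C_0$, then there are $L^2$ functions $\kappa_0,\kappa$, independent of $u$, such that
\begin{equation}\label{first}
\|V_u-\kappa_0u-\kappa\cdot\nabla u\|_{L^2(B)}\le C(n,C_0)\,\mu^{5/4}\|u\|_{C^2(\ov B)}.
\end{equation}
\end{lem}

\begin{proof}
Pull everything back by $\Theta$. Then $P$ and its transpose $P^t$ with respect to $dV_g$ are as in Proposition \ref{prop:est}, and the supports lie in $B_{1/3}$. Take $\tau=(C\mu)^{-1/2}$, so that the coefficients of $M$ are bounded by $\tau^{-2}$.

Inequality \eqref{fiber}, with the fixed parameter $\tau_0$, shows that $P$ and $P^t$ are bounded below from $H^2_0(B)$ to $L^2(B)$. The same is true of $P+M$ for small $\mu$. Let $\mc H$ be the space of solutions of $Pu=0$ in $L^2(B)$. Its orthogonal complement is $P^tH^2_0(B)$.

We have $\|V_u\|_{H^2}\le C\|u\|_{H^2(B_{1/3})}$. So $u\mapsto V_u$ is linear, and it extends to $\mc H$ by Lemma \ref{lem:jet}. By interior regularity it is Hilbert--Schmidt from $\mc H$ to $H^2$. It therefore has a kernel $k_0\in H^2(B_y;L^2(B_x))$.

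For each $y$, inequality \eqref{fiber} and the Lax--Milgram lemma give a unique $\chi\in H^2_0(B)$ with
$$
\int_BW(k_0-P^t\chi)\,\Delta_g\chi'\,dV_g(x)=0\qquad\text{for all }\chi'\in H^2_0(B).
$$
The solution operator is smooth in $y$. Hence $k=k_0-P^t\chi$ lies in $H^2(B_y;L^2(B_x))$, and
$$
\Delta_x^*k=0,\qquad V_u(y)=\int_Bk(x,y)u(x)\,dV_g(x)\quad\text{for }u\in\mc H.
$$

Interior estimates on the ball of radius $\tau^{-1/2}$ about $y$ give
$$
|Mu(y)|\le C\mu\tau^{1+n/4}\Big(\int_BW^{-1}u^2\,dV_g(x)\Big)^{1/2},\qquad u\in\mc H.
$$
By the Riesz theorem, $u\mapsto-Mu(y)$ has a kernel $F(x,y)$ with $\|F\|\le C\mu\tau^{1+n/4}$. Since $(P+M)V_u=-Mu$, the function $(P+M)_yk-F$ is orthogonal to $\mc H$ for almost every $y$. So it equals $P^t_x\ell$, where $(k,\ell)$ is a test pair. Now \eqref{est} gives
$$
\|k\|\le C\mu\tau^{1/2+n/4}.
$$

Expand $u(x)=u(y)+z\cdot\pd u(y)+O(|z|^2\|u\|_{C^2})$ in the formula for $V_u$. The first two terms define $\kappa_0$ and $\kappa$. Since $\int W^{-1}|z|^4dx\le C\tau^{-2-n/2}$, the remainder has $L^2$ norm at most
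$$
C\tau^{-1-n/4}\|k\|\,\|u\|_{C^2}\le C\mu\tau^{-1/2}\|u\|_{C^2}.
$$
This is \eqref{first}.
\end{proof}

Let $L,\ti L$ be elliptic operators on $\ov\Omega$, and let $v_h,\ti v_h$ be their solutions with boundary values $h$. We call them \textit{equivalent} if there are a diffeomorphism $\Phi$ of $\ov\Omega$ fixing $\pd\Omega$ and a function $\rho>0$ such that
\begin{equation}\label{equiv}
\ti v_h\circ\Phi=\rho\,v_h\qquad\text{for all }h.
\end{equation}

\begin{prop}\label{prop:lin}
Let $n\ge3$, and let $L_0=\nabla\cdot(J\nabla+\beta)$ be smooth and elliptic on $\ov\Omega$. Assume one of the following.

(a) $L_0=\nabla\cdot\gamma\nabla$ with $\gamma$ scalar, and $K=\ov\Omega$.

(b) $K=\ov\Omega\cap\ov B_r(x_0)$, where $x_0\in\ov\Omega$ and $r$ is small depending on $L_0$.

\noindent
Let $L,\ti L$ be sufficiently close to $L_0$ and equal outside $K$. If $\nabla\ti v_h=\nabla v_h$ on $\pd\Omega$ for all $h$, then $L$ and $\ti L$ are equivalent.
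\end{prop}

\begin{proof}
\textbf{Step 1.} We fix a gauge.

Extend $L_0$, keeping its form, to a large ball $D$. Its Dirichlet problem on $D$ is uniquely solvable. Extend $L$ to a nearby operator $P$ on $\ov D$. By Lemma \ref{lem:jet} and compactness, there is a finite vector $\mb v$ of solutions of $P$ in $D$ whose $2$-jets span the hyperplane $\{Pv=0\}$ at each point of $\ov\Omega$. We choose its boundary values on $\pd D$ once, for $L_0$. Then all bounds below are uniform for $L$ near $L_0$.

Let $\ti{\mb v}$ solve $\ti L\ti{\mb v}=0$ with $\ti{\mb v}=\mb v$ on $\pd\Omega$. The difference $\ti{\mb v}-\mb v$ is small and has zero Cauchy data. By unique continuation it vanishes outside $K$. The vectors $\mb v,\pd_1\mb v,\dots,\pd_n\mb v$ are independent at each point. So the implicit function theorem gives a smooth pair $(\Phi,\rho)$ close to $(\id,1)$ with
\begin{equation}\label{perp}
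\mb V:=\rho^{-1}\,\ti{\mb v}\circ\Phi-\mb v\ \perp\ \mb v,\pd_1\mb v,\dots,\pd_n\mb v\qquad\text{pointwise.}
\end{equation}
The pair $(\Phi-\id,\rho-1)$ has zero Cauchy data and vanishes outside $K$. In particular, $\Phi$ is a diffeomorphism of $\ov\Omega$.

Let $Q$ be the operator obtained from $\ti L$ by the substitution $w=\rho^{-1}\ti v\circ\Phi$. We multiply it by a positive function so that its principal matrix has the same trace as that of $L$. Put $M=Q-L$ in $\Omega$ and $M=0$ outside $\Omega$. Let $\mu$ be the supremum of the coefficients of $M$. It is small, and it suffices to prove $\mu=0$.

\medskip
\textbf{Step 2.} We show that $\mu=0$.

Let $Pu=0$ in $D$. Solve $Qw=0$ in $\Omega$ with $w=u$ on $\pd\Omega$, and let $V_u$ be $w-u$ extended by zero. The operators $Q$ and $L$ have the same Cauchy data. So $V_u\in H^2(D)$, it is supported in $K$, and $(P+M)(u+V_u)=0$. Also $V_{\mb v}=\mb V$.

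In case (a), we replace $P$ by $\gamma^{-1/2}P\gamma^{-1/2}$ and rescale so that $D=B_2$ and $\ov\Omega\subset B_{1/4}$. In case (b), we make the principal part of $L_0$ at $x_0$ the Laplacian by a linear change of variables, and then dilate a ball of radius $Cr$ to $B$. In both cases Lemma \ref{lem:first} applies if $\mu>0$, and these changes preserve the form of \eqref{first}. By \eqref{perp}, we get
$$
\|\mb V\|_{L^2(\Omega)}\le C\mu^{5/4}.
$$

On the other hand, $M\mb v=-Q\mb V$ in $\Omega$. At each point, an operator that annihilates the $2$-jets of $\mb v$ is a multiple of $L$, and no nonzero multiple of $L$ has a trace-free principal matrix. Hence $\mu\le C\|\mb V\|_{C^2(\ov\Omega)}$. For a large $N=N(n)$, interpolation gives
$$
\mu\le C\|\mb V\|_{L^2(\Omega)}^{9/10}\|\mb V\|_{C^N(\ov\Omega)}^{1/10}\le C\mu^{9/8}.
$$
Since $\mu$ is small, $\mu=0$.
\end{proof}

\subsection{Variation of the gauge}\label{sec:gauge}

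We return to $n\ge2$.

\begin{lem}\label{lem:gauge}
Suppose $L_f$ and $\ti L_f$ are equivalent for all $f$ in an open set. Then $(\Phi_f,\rho_f)$ is unique and is smooth in $(f,x)$. Along any curve in this set on which $u_f(x)$ is constant,
\begin{equation}\label{var}
\frac d{dt}\Phi_f(x)=D\Phi_f\,\mathsf C\,\frac d{dt}\nabla u_f(x),\qquad
\frac d{dt}\ti u_f(\Phi_f(x))=\nabla\ti u_f(\Phi_f(x))\cdot\frac d{dt}\Phi_f(x).
\end{equation}
Here $\mathsf C=\mathsf C(f,x)$ is a symmetric matrix. If $n\ge3$, then $\mathsf C=0$. If $n=2$, then $\tr(S^{-1}\mathsf C)=0$.
\end{lem}

\begin{proof}
Let $v_1,\ti v_1>0$ be the solutions with boundary value $1$. By Lemma \ref{lem:jet}, finitely many quotients $\ti v_h/\ti v_1$ embed $\ov\Omega$, and they still do so for nearby $f$. By \eqref{equiv}, $(\ti v_h/\ti v_1)\circ\Phi_f=v_h/v_1$. This gives uniqueness and smoothness.

Let $\pd_h$ denote differentiation with respect to $f$ in the direction $h$. Put
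$$
Z_h=(D\Phi)^{-1}\pd_h\Phi,\qquad e_h=\rho^{-1}(Z_h\cdot\nabla\rho-\pd_h\rho).
$$
Differentiating \eqref{equiv} in a direction $h'$ gives
$$
e_{h'}v_h+Z_{h'}\cdot\nabla v_h=\pd_h\pd_{h'}u-\rho^{-1}(\pd_h\pd_{h'}\ti u)\circ\Phi .
$$
The right side is symmetric in $h$ and $h'$, and the $1$-jets of the $v_h$ are arbitrary. So $(e_h,Z_h)$ is obtained from $(v_h,\nabla v_h)$ by a symmetric matrix that is smooth in $x$. In particular,
$$
Z_h=\mathsf E\,v_h+\mathsf C\,\nabla v_h
$$
for a vector $\mathsf E$ and a symmetric matrix $\mathsf C$. If $v_h(x)=0$, then also $\ti v_h(\Phi(x))=0$, and \eqref{var} follows.

By \eqref{equiv} and Lemma \ref{lem:jet}, the principal parts are proportional:
\begin{equation}\label{conf}
D\Phi\,S(ju)\,D\Phi^T=\lambda\,\ti S(j\ti u)\circ\Phi,\qquad\lambda>0.
\end{equation}
Choose $h$ with $v_h(x)=0$, $\nabla v_h(x)=0$ and $D^2v_h(x)=H$, where $H$ is any symmetric matrix with $\tr(SH)=0$. Then $Z_h(x)=0$ and $DZ_h(x)=\mathsf CH$, and the $1$-jet of $\ti v_h$ vanishes at $\Phi(x)$. Differentiating \eqref{conf} shows that $\mathsf CHS+SH\mathsf C$ is a multiple of $S$.

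After a linear change of variables, $S=I$ and $\mathsf C$ is diagonal. Off-diagonal matrices $H$ then give $\mathsf C_{ii}+\mathsf C_{jj}=0$ for all $i\ne j$. This proves both assertions about $\mathsf C$.
\end{proof}

\section{Proofs of Theorems}\label{sec:proof}

We begin with Theorem \ref{thm:main}. If $a=\ti a$ on $\mc R_a$, then each $u_f$ solves both equations with the same flux, so $\Gamma_a=\Gamma_{\ti a}$.

Conversely, assume $\Gamma_a=\Gamma_{\ti a}$. At a constant $s$, the linearized operator is $L_s=\nabla\cdot a(x,s,0)\nabla$. A smooth positive scalar conductivity is determined by its DN map \cite{SU,N}. Hence
\begin{equation}\label{const}
\ti L_s=L_s\qquad\text{for all }s\in\re.
\end{equation}
Define the open set
$$
\mc G=\{f\in C^\infty(\pd\Omega):ju_f(\ov\Omega)\cap\supp(a-\ti a)=\emptyset\}.
$$
On $\mc G$ we have $\ti u_f=u_f$ and $\ti L_f=L_f$, and by continuity the same holds on $\ov{\mc G}$. There is a converse.

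\begin{lem}\label{lem:same}
If $\ti u_f=u_f$ for all $f$ in an open set $\mc U$, then $\mc U\subset\mc G$.
\end{lem}

\begin{proof}
Differentiating gives $\ti v_h=v_h$, so $\ti L_f=\kappa L_f$ for some function $\kappa$, by Lemma \ref{lem:jet}. Testing the principal parts on a vector orthogonal to $\nabla u_f$ gives $\kappa=(\ti a/a)(ju_f)$. By Proposition \ref{prop:bdy}, $\kappa=1$ on $\pd\Omega$. Also $L_f^t\kappa=\ti L_f^t1=0$, so $\kappa\equiv1$. Thus $a=\ti a$ on $\{ju_f(x):f\in\mc U,\ x\in\ov\Omega\}$, and this set is open in $\mc J$.
\end{proof}

\bigskip\noindent
\textbf{The case $n\ge3$}

\medskip
\textbf{Step 1.} Constants belong to $\mc G$.

Let $s_0\in\re$. By \eqref{const}, Proposition \ref{prop:bdy} and Proposition \ref{prop:lin}(a), the operators $L_f$ and $\ti L_f$ are equivalent for $f$ in a neighborhood of $s_0$. For $f$ in a smaller neighborhood and any $x$, the path \eqref{path} stays in the first one.

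By Lemma \ref{lem:gauge}, both $\Phi_f(x)$ and $\ti u_f(\Phi_f(x))$ are constant along this path. At its constant endpoint they equal $x$ and $u_f(x)$. So $\ti u_f=u_f$ for $f$ near $s_0$, and Lemma \ref{lem:same} applies.

\medskip
\textbf{Step 2.} A first contact occurs at one point.

Let $\mc X=e^{\Delta_{\pd\Omega}}L^2(\pd\Omega)$, with the Hilbert norm carried over from $L^2$. It is dense in $C^\infty(\pd\Omega)$, and its closed balls are compact there. Fix $\Lambda>0$ and put
$$
F(\sigma,h)=\Lambda\tanh(\sigma+h),\qquad\sigma\in\re .
$$
We claim that $F(\re\times\mc X)\subset\mc G$. This suffices. Indeed, as $\Lambda$ varies these functions are dense in $C^\infty(\pd\Omega)$, so $a=\ti a$ on $\mc R_a$ by continuity.

Suppose the claim is false, and let $\theta$ be the infimum of $\|h\|_{\mc X}$ over the pairs with $F(\sigma,h)\notin\mc G$. As $\sigma\to\pm\infty$ we have $F(\sigma,h)\to\pm\Lambda\in\mc G$, uniformly for bounded $h$. So the infimum is attained at some $(\sigma_0,h_0)$, and $\theta>0$ by Step 1. Put $f_0=F(\sigma_0,h_0)$. Then $f_0\in\ov{\mc G}\setminus\mc G$, and in particular $\ti L_{f_0}=L_{f_0}$.

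Suppose $ju_{f_0}(x)\in\supp(a-\ti a)$. The map $\Pi_x(\sigma,h)=(u_F(x),\nabla u_F(x))$ is a submersion, by Lemma \ref{lem:jet} and the density of $\mc X$. On its level set through $(\sigma_0,h_0)$ we have $F\notin\mc G$, so $\|h\|_{\mc X}$ is minimal at $(\sigma_0,h_0)$. By the Lagrange multiplier rule, the nonzero functional $\langle h_0,\cdot\rangle_{\mc X}$ is a linear combination of the components of $d\Pi_x$.

For $x\ne x'$, the components of $d\Pi_x$ and $d\Pi_{x'}$ together are linearly independent, again by Lemma \ref{lem:jet}. Hence there is exactly one such point, which we call $x_0$.

\medskip
\textbf{Step 3.} We continue past the contact.

Take $r$ from Proposition \ref{prop:lin}(b) for $L_0=L_{f_0}$. For $f$ near $f_0$, the jets of $u_f$ avoid $\supp(a-\ti a)$ outside $B_r(x_0)$. So $u_f$ solves the equation of $\ti a$ there. By Proposition \ref{prop:bdy} and unique continuation from $\pd\Omega$, we get $\ti u_f=u_f$, and hence $\ti L_f=L_f$, outside $\ov B_r(x_0)$. Proposition \ref{prop:lin}(b) now shows that $L_f$ and $\ti L_f$ are equivalent for all $f$ in a neighborhood $\mc U$ of $f_0$.

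Every $f$ near $f_0$ has the form $F(\sigma_0,h)$, with $h\in C^\infty(\pd\Omega)$ near $h_0$. Since $\pd_\sigma F>0$, Lemma \ref{lem:direct} gives $\pd_\sigma u_F>0$. So for each $x$ there is a path
$$
F(\sigma(t),(1-t)h),\qquad 0\le t\le t_0,\qquad\sigma(0)=\sigma_0,
$$
along which $u(x)$ is constant. For a small fixed $t_0>0$, these paths stay in $\mc U$ for all $x\in\ov\Omega$ and all $h$ near $h_0$.

When $h=h_0$, the endpoints form a compact subset of $\mc G$, because $\|(1-t_0)h_0\|_{\mc X}<\theta$. So the endpoints lie in $\mc G$ for all $h$ near $h_0$. At these endpoints $\Phi=\id$ and $\ti u=u$. By Lemma \ref{lem:gauge}, $\ti u_f(x)=u_f(x)$ for all $x$ and all $f$ near $f_0$. Lemma \ref{lem:same} gives $f_0\in\mc G$, a contradiction. This proves Theorem \ref{thm:main} for $n\ge3$.

\bigskip\noindent
\textbf{The case $n=2$}

\medskip
\textbf{Step 1.} The linearizations are equivalent.

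We use \cite[Theorem 1.1]{IUY} with data on the whole boundary. It concerns two smooth operators on a planar domain, of the form $\Delta_g$ plus lower order terms, whose metrics are conformal to first order on $\pd\Omega$. If their Cauchy data agree, then they differ by a diffeomorphism fixing $\pd\Omega$, multiplication by a positive function, and conjugation by some $e^\eta$ with $\eta|_{\pd\Omega}=0$.

By Proposition \ref{prop:bdy}, $L_f$ and $\ti L_f$ have the same Cauchy data, and $S=\ti S$ on $\pd\Omega$. A change of variables $x+\frac12\mathrm{dist}(x,\pd\Omega)^2\xi(x)$, cut off in a thin collar, preserves the Cauchy data. It changes $\pd_\nu\ti S$ by $\pm(\xi\otimes S\nu+S\nu\otimes\xi)$. These matrices and $S$ span all symmetric $2\times2$ matrices, so the first order condition can be arranged. Hence $L_f$ and $\ti L_f$ are equivalent for every $f$, and Lemma \ref{lem:gauge} applies everywhere.

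\medskip
\textbf{Step 2.} The gauge is trivial to infinite order at $p=0$.

We work in finite dimensional families of boundary data that are large enough to realize all jets in Lemma \ref{lem:jet}. By \eqref{var}, there are locally smooth functions $X$ and $U$ with
$$
\Phi_f(x)=X(ju_f(x)),\qquad\ti u_f(\Phi_f(x))=U(ju_f(x)).
$$
Enlarging the family does not change them. So, near constant data, their Taylor coefficients at $p=0$ are well defined smooth functions on $\ov\Omega\times\re$. By \eqref{const}, $X(x,s,0)=x$ and $U(x,s,0)=s$.

Suppose $X-x=O(|p|^m)$ for all $(x,s)$, where $m\ge1$, and let $X_m$ be its part of degree $m$. We show that $X_m=0$. Use the complex coordinate $z=x^1+ix^2$, and put $w=(p_1-ip_2)/2$ and $a_0=a(x,s,0)$. Fix $(x,s)$. Choose solutions depending smoothly on a small $w\in\mathbb C$, constant for $w=0$, with
$$
u(x)=s,\qquad u_z(x)=w,\qquad u_{zz}(x)=0.
$$
The equation gives
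$$
u_{z\bar z}(x)=-\tfrac12(\log a_0)_{\bar z}\,w-\tfrac12(\log a_0)_z\,\bar w+O(|w|^2).
$$
By \eqref{var}, $U-s=O(|p|^{m+1})$. So at $x$ we have
$$
D\Phi=I+O(|w|^m),\qquad\ti u_z\circ\Phi=w+O(|w|^{m+1}).
$$
Also $\pd_pX=D\Phi\,\mathsf C$ and $S=a_0I+O(|w|)$. Hence $\pd_pX_m$ is symmetric and trace-free. In complex notation, this says $X_m=\gamma(x,s)w^m$.

Isotropy gives $S(dz,dz)=2\bar w(a_{p_1}+ia_{p_2})$. Similarly, $\ti S(dz,dz)$ at $\Phi(x)$ is $\bar w$ times a smooth function of $w$, up to $O(|w|^{m+1})$. Evaluating \eqref{conf} on $dz$ gives
$$
\Phi_z^2\,S(dz,dz)+2\Phi_z\Phi_{\bar z}\,S(dz,d\bar z)+\Phi_{\bar z}^2\,S(d\bar z,d\bar z)=\lambda\,\ti S(dz,dz).
$$
Since $S(dz,d\bar z)=2a_0+O(|w|)$, the Taylor coefficient of $w^m$ in $\Phi_{\bar z}$ vanishes. But
$$
\Phi_{\bar z}=\gamma_{\bar z}w^m+m\gamma w^{m-1}u_{z\bar z}+O(|w|^{m+1}),
$$
so $\gamma_{\bar z}=\frac m2(\log a_0)_{\bar z}\gamma$. Thus $a_0^{-m/2}\gamma$ is holomorphic in $z$. It vanishes on $\pd\Omega$ because $\Phi$ fixes $\pd\Omega$, so $\gamma=0$. By induction, $X-x$ vanishes to infinite order at $p=0$.

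\medskip
\textbf{Step 3.} Continuation in the gradient.

Fix $f$ and $x$, and put $s=u_f(x)$. Near each point of the path \eqref{path}, we have a local function $p\mapsto X(x,s,p)$ with differential $D\Phi\,\mathsf C$. Since $\det D\Phi>0$ and $\tr(S^{-1}\mathsf C)=0$, it satisfies $|\pd_pX|^2\le-C\det\pd_pX$. So it is quasiregular after a reflection.

A nonconstant planar quasiregular map is a holomorphic function composed with a quasiconformal map, and the latter has a H\"older continuous inverse \cite{AIM}. Such a map is therefore not constant to infinite order at any point. It follows that the set of $t$ for which $X(x,s,\cdot)$ is locally constant at $f_t$ is both open and closed. It contains $t=0$ by Step 2.

Hence $\Phi_f(x)=x$, and \eqref{var} gives $\ti u_f(x)=u_f(x)$. Lemma \ref{lem:same} completes the proof of Theorem \ref{thm:main}.

\bigskip\noindent
\textbf{Proof of Theorem \ref{thm:hom}}

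\medskip
Fix $(x_0,s_0,p_0)\in\mc J$. Write $p_0=t_0e$ with $|e|=1$, and put $m=t_0a(s_0,p_0)$. By ellipticity, $t\mapsto t\,a(s,te)$ has positive derivative. Since $a\ge1$, it takes the value $m$ at a unique point $t=\Psi(s)$, where $\Psi$ is smooth and $|\Psi|\le|m|$.

The solution of $U'=\Psi(U)$, $U(0)=s_0$, therefore exists on $\re$. The function $u(x)=U(e\cdot(x-x_0))$ has constant flux $me$, so it solves \eqref{eq}. It satisfies $ju(x_0)=(x_0,s_0,p_0)$. Hence $\mc R_a=\mc J$, and Theorem \ref{thm:main} applies.

\bigskip\noindent
\textbf{Proof of Theorem \ref{thm:ex}}

\medskip
After a translation and a dilation, $\ov B_1\subset\Omega$. Put $r_k=1-2^{-k}$ for $k\ge1$. For $j=\pm k$, choose closed spherical shells $R_j$ and radial cutoffs $\chi_j\ge0$ equal to $1$ on $R_j$, with disjoint supports in $\{r_k<|x|<r_{k+1}\}$.

Let $\psi_k\ge0$ be a cutoff equal to $1$ on $[k+\frac13,k+\frac23]$ and supported in $(k+\frac14,k+\frac34)$, and put $\psi_{-k}(s)=\psi_k(-s)$. Let $\vartheta$ be smooth and non-decreasing, equal to $0$ near $0$ and to $1$ on $[\frac1{20},\infty)$. For constants $N_j>0$, define
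$$
a(x,s,p)=1+\vartheta(|p|)\sum_jN_j\,\chi_j(x)\psi_j(s).
$$
Only finitely many terms are nonzero when $s$ is bounded. So $a$ is smooth and satisfies \eqref{grow} with $\lambda_0=1$.

We claim that if $N_{\pm k}$ are large, depending only on $k$ and the cutoffs, then every solution with $\min_{\ov B_{1/2}}|u|\le1$ satisfies
\begin{equation}\label{claim}
\max_{\ov B_{r_k}}|u|\ge k+1\quad\Longrightarrow\quad\max_{\ov B_{r_{k+1}}}|u|\ge k+2 .
\end{equation}

Suppose that $|u|\le k+2$ in $B_{r_{k+1}}$, and that $u\ge k+1$ at some point of $\ov B_{r_k}$. The other sign is treated in the same way with $R_{-k}$. By the maximum principle, $u$ takes values $\ge k+1$ and $\le1$ on the middle sphere of $R_k$.

The bounded functions $(u-k-\frac34)_+$ and $(k+\frac14-u)_+$ are subharmonic inside $R_k$, since $a=1$ where they are positive. By the mean value inequality, each is positive on a subset of $R_k$ of measure at least $c_k>0$. So the truncation $v$ of $u$ to $[k+\frac13,k+\frac23]$ takes each endpoint value on a set of measure at least $c_k$.

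Apply Caccioppoli's inequality with a cutoff whose gradient is supported where $a\equiv1$. This gives $\int_{R_k}a|\nabla u|^2\le C_k$, with $c_k$ and $C_k$ independent of all the $N_j$. Hence
$$
\int_{R_k}\big(|\nabla v|-\tfrac1{20}\big)_+^2\le C_k/N_k .
$$
If this happened for arbitrarily large $N_k$, a weak $H^1$ limit of the functions $v$ would have $|\nabla v|\le\frac1{20}$ and oscillation $\frac13$ on $R_k$. That is impossible, because $R_k$ has intrinsic diameter less than $5$. This proves \eqref{claim}.

Solutions are bounded on $\ov B_1$. So by \eqref{claim}, a solution with $|u|\le1$ somewhere in $B_{1/2}$ has $|u|<2$ throughout $B_{1/2}$. It is harmonic there, and so $|\nabla u|\le C(n)$ in $B_{1/4}$. Therefore $\mc R_a$ does not meet the set
$$
\{|x|<\tfrac14,\ |s|<1,\ |p|>C(n)\}.
$$
Take nonzero cutoffs $0\le\chi\in C_c^\infty(B_{1/4})$ and $0\le\psi\in C_c^\infty(-1,1)$, and put
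$$
\ti a=a+\chi(x)\psi(s)\,\vartheta(\varepsilon|p|).
$$
This also satisfies \eqref{grow} with $\lambda_0=1$. For small $\varepsilon>0$ we have $\ti a=a$ on $\mc R_a$. Hence $\Gamma_{\ti a}=\Gamma_a$, although $\ti a\not\equiv a$.

\end{document}
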